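\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\cR}{\mathcal R}
\newcommand{\hR}{\widehat{\mathcal R}}
\newcommand{\sK}{\mathsf K}
\newcommand{\one}{\mathbf 1}
\newcommand{\ii}{\mathrm i}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pr}{\mathrm{pr}}

\title{Periodic and aperiodic lozenge tilings of the hexagon via harmonic maps to a tripod}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
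We study lozenge tilings of a large hexagon with Fock's weights on an M-curve of any genus. These weights have a free parameter on every line of lozenges. They include the $q^{\mathrm{Volume}}$ model, weights depending arbitrarily on one coordinate, and all doubly periodic weights. In the first part we construct the $S$-curves of the associated non-Hermitian orthogonality as the zero set of a harmonic map to a tripod, and we prove strong asymptotics for the Christoffel--Darboux kernel. For doubly periodic weights this holds for all periods, weights and side ratios, critical cases included. For aperiodic weights we need weak convergence of the parameters to a non-degenerate limit, but no smoothness and no rate. In the second part we obtain steepest descent contours from a minimum principle, and deduce Gibbs, Airy and Pearcey asymptotics for the inverse Kasteleyn matrix. In particular, the boundary of a frozen corner converges to the extended Airy point process even when the weights have no local regularity.
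\end{abstract}

\maketitle

\section{Introduction}

Duits and Kuijlaars \cite{DK} wrote the correlation kernel of a weighted lozenge tiling of a hexagon as a double contour integral. Its integrand contains the Christoffel--Darboux kernel of non-Hermitian orthogonal polynomials, which are matrix valued for doubly periodic weights. Two steps lead from this formula to limit theorems. One must find the $S$-curve that governs the polynomials and derive their asymptotics. One must then find steepest descent contours inside the domains where these asymptotics hold.

Both steps have been completed for a few weightings of the regular hexagon. These are the period two models of \cite{CDKL,Ch}, the $q^{\mathrm{Volume}}$ model treated by Barhoumi and Duits \cite{BD}, which is our starting point, and a family with period $3\times3$ \cite{Kui,HK}. In each case the $S$-curve is explicit and the contours come from inequalities special to the model. Van Horssen and Kuijlaars \cite[Section 1.4]{HK} ask for the same analysis for all periods, weights and side ratios. The $S$-curve problem on the spectral curve was studied in \cite{BGK}, and limit shapes were related to a double cover of that curve in \cite{BoB}. Much more is known for the periodic Aztec diamond \cite{CJ,BB,BT}, where no $S$-curve is needed, and for uniform weights \cite{AH}.

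Here we give a method for both steps that uses no explicit solution and no periodicity. The orthogonality is rewritten as a relation $f_1+f_2+f_3=0$ that is symmetric in the three lattice directions. In such a relation the two largest terms are comparable, so the growth rates of the $f_l$ define a map to a tripod. We construct this map by minimizing an energy. Its subharmonicity then also yields the contours.

Several ideas come from other settings. Harmonic maps to trees were developed in \cite{GS} and used to construct quadratic differentials in \cite{W}. The inequalities (T2) below are a version of those for segregated densities in \cite{CTV}. Our branching contours resemble spectral networks \cite{GMN}. The local parametrices are the standard ones \cite{DKMVZ,CK}, and the counting of critical points follows \cite{BB,HK}.

\subsection{General set-up}
Throughout, $\{i,j,k\}=\{1,2,3\}$, indices are read modulo $3$, $\one=(1,1,1)$ and $[x]=x_1+x_2+x_3$. Given positive integers $a_1,a_2,a_3$, put $M=[a]$ and $\lambda_i=a_j+a_k$. The honeycomb lattice has white vertices $n\in\mathbb Z^3$ with $[n]=M-1$, black vertices $m\in\mathbb Z^3$ with $[m]=M-2$, and edges $(m,m+e_i)$. The \emph{hexagon} consists of the vertices whose $i$th coordinate lies in $[0,\lambda_i)$ for each $i$. Its dimer covers are the lozenge tilings of the $a_1\times a_2\times a_3$ hexagon.

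Let $\cR$ be an M-curve of genus $g\ge0$, with conjugation $\tau$, outer oval $O_0$ and inner ovals $O_1,\dots,O_g$. Let $\cR_0$ be one of its open halves; it is a planar domain. Fix disjoint closed arcs $J_1,J_2,J_3\subset O_0$, in positive order on $\partial\cR_0$. Their union is $J$, and the three arcs of $O_0\setminus J$ are the \emph{gaps}. Choose \emph{angles} $\alpha_{i,r}$, $r\in\mathbb Z$, in the interior of $J_i$, and set
\[
D(x)=\sum_i\int_0^{x_i}\delta_{\alpha_{i,\lceil s\rceil}}\,ds\quad(x\in\mathbb R^3),\qquad A_i=D(\lambda_ie_i),\qquad A=A_1+A_2+A_3 .
\]
For integer $x$ we regard $D(x)$ as a divisor. Finally, let $L$ be a real line bundle of degree $M-1+g$ that is non-orientable over each inner oval. A real section of such a bundle vanishes on each inner oval. Hence
\begin{equation}\label{van}
\text{a real line bundle of degree $<g$, non-orientable over $O_1,\dots,O_g$, has no non-zero section.}
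\end{equation}
By \eqref{van} and Riemann--Roch there are non-zero real sections
\[
\psi_n\in H^0\big(L(-D(n))\big),\qquad \chi_m\in H^0\big(K_\cR\otimes L^{-1}(D(m+\one))\big),
\]
unique up to scale. Each has one zero on every inner oval and no others. For an edge $e=(m,m+e_i)$ the form $\psi_{m+e_i}\chi_m$ has exactly two poles. Define $\sK(e)=\sK(m,m+e_i)$ by requiring that
\[
\omega_e=\sK(e)\,\psi_{m+e_i}\chi_m\quad\text{has residue $-1$ on $J_{i+1}$ and residue $+1$ on $J_{i+2}$.}
\]
Up to gauge, $\sK$ is Fock's Kasteleyn operator and $\psi,\chi$ are its kernel functions \cite{Fock,BCT}. It satisfies the Kasteleyn sign condition \cite[Proposition 31]{BCT}. We give a tiling probability proportional to $\prod|\sK(e)|$ and write $\sK^{-1}$ for the inverse on the hexagon. By \cite{Ken}, distinct edges $(m_r,n_r)$ are all present with probability $\det[\sK(m_s,n_s)\sK^{-1}(n_r,m_s)]$.

\subsection{Specializations}\label{ex}
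Take $g=0$, $\alpha_{1,r}=0$, $\alpha_{2,r}=\infty$ and $\alpha_{3,r}=-y_r$, with the $y_r$ in a compact subset of $(0,\infty)$. Then $\psi_n=z^{n_1}\prod_{r\le n_3}(z+y_r)$, and the three lozenges in column $r$ have weights $1,y_r,1$. The choice $y_r=q^r$ with $\log q$ of order $1/M$ is the model of \cite{BD}. The $y_r$ may equally be quasi-periodic or sampled at random.

Every doubly periodic positive weighting is gauge equivalent to a Fock weighting whose angles are periodic in $r$. This follows from \cite{KO} and \cite[Theorem 49, Remark 50]{BCT}; see also \cite[Section 2.4]{BT}.

\section{Statement of results}

From now on $\cR$ and the arcs $J_i$ are fixed, while $a_i$, the angles and $L$ depend on a parameter $N\to\infty$. We assume that
\[
a_i/N\to a_i^\infty>0,\qquad A_i/N\to\mu_i\ \text{ weakly},
\]
and that each $\mu_i$ is the sum of finitely many atoms and a measure with continuous logarithmic potential. Bounded densities are allowed, for example.

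Fix a probability measure $\mu_*$ with smooth density on a short subarc of $J$, away from the point being studied. For a signed measure $\mu$, let $U^\mu$ be the solution of $\Delta U^\mu=2\pi(\mu-\mu(\cR)\mu_*)$ with mean zero.

\subsection{The Christoffel--Darboux kernel}
Let $E$ be the rank two bundle whose local sections are the triples $(f_1,f_2,f_3)$ with
\[
f_l\in L(-A_l),\qquad f_1+f_2+f_3=0 .
\]
It has degree $2g-2$. If $H^0(E)=0$, then $E$ has a Cauchy kernel $\mathbf R(z,w):E_w\to E_z$. This is a one-form in $w$, holomorphic except for the pole $dw/(w-z)$ on the diagonal. It plays the role of the Christoffel--Darboux kernel; see Remark \ref{op}.

For a real meromorphic form $\omega$ with all its poles on $J\setminus J_l$, put
\[
I_l(\omega;p)=\frac1\pi\im\int_{J_l}^p\omega ,
\]
integrating in $\overline{\cR_0}$. This is well defined because the periods along the inner ovals are real. If $\omega$ has no poles on $J_i\cup J_j$, then $I_i=I_j$. We may therefore set
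\[
G_p(n,m)=I_l(\psi_n\chi_m;p)\quad\text{for any $l$ with }n_l>m_l .
\]
These are the whole-plane inverses of \cite{BCT}. For periodic weights they describe a liquid, smooth or frozen Gibbs measure according as $p$ lies in $\cR_0$, on an inner oval or on $O_0$.

\begin{proposition}\label{formula}
Suppose $H^0(E)=0$ and let $n,m$ be in the hexagon. There is a unique decomposition $\psi_n=\sum_l\psi_n^{(l)}$ with $\psi_n^{(l)}\in H^0(L(-A_l))$. For every $p\in\overline{\cR_0}$ that is not an angle,
\[
\sK^{-1}(n,m)=G_p(n,m)-\sum_lI_l\big(\chi_m\psi_n^{(l)};p\big).
\]
\end{proposition}

\subsection{The tripod map}
\begin{definition}
A \emph{tripod map} for measures $\nu_i$ on $J_i$ is a continuous $\tau$-invariant map $v:\cR\to[-\infty,\infty]^3$ with the following properties.
\begin{itemize}
\item[(T1)] At each point, $v$ is a permutation of $(-t,t,t)$ for some $t=:|v|\ge0$.
\item[(T2)] $\Delta v_i=\pi(\nu_i-\nu_j-\nu_k)+2\pi\sigma_i$ with measures $\sigma_i\ge0$.
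\item[(T3)] Where $v\ne0$, $(2\partial v_i)^2$ agrees with a quadratic differential $Q$ holomorphic on $\cR\setminus J$.
\end{itemize}
Points of $\Omega_i=\{v_i<0\}$ have \emph{color} $i$. A point is \emph{special} if it lies in all three $\overline{\Omega_i}$. A \emph{junction} is a special point in $\cR_0$, or an inner oval that meets all three $\overline{\Omega_i}$. It is \emph{proper} if it is a point, or an oval that meets all three $\Omega_i$.
\end{definition}

\begin{proposition}\label{exist}
There is a tripod map for $(A_1,A_2,A_3)$ with $Q$ meromorphic on $\cR$ and poles only at the angles. It has at most one junction. The measure $\sigma_i$ has mass $a_i$ and lives on the analytic arcs separating $\Omega_j$ from $\Omega_k$.
\end{proposition}

Below, $v$ denotes such a map. Across the arcs carrying $\sigma_i$ we have $v_i=|v_j|$ with $v_j$ harmonic, and this is the $S$-property. The three level curves joining the two endpoints in \cite[Section 4]{BD} are the prototype.

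Let $\pr:\hR\to\cR$ be the Riemann surface of $\sqrt Q$, possibly disconnected. It carries a function $u$ with $2\partial u=\sqrt Q$ and $|u|=|v|$. Over a disc in which color $k$ is absent, $u=v_i$ on one sheet and $u=v_j$ on the other.

\begin{definition}
The sequence is \emph{regular} if one of the following holds.
\begin{itemize}
\item[(i)] $v/N$ converges in $L^1$ to a tripod map $v^\infty$ for $(\mu_i)$ that has a proper junction.
\item[(ii)] $A_i=N\mu_i$ and $v=Nv^\infty$, with $v^\infty$ independent of $N$.
\end{itemize}
\end{definition}

Case (ii) covers \emph{every} doubly periodic weighting, with sides $Na_i^\infty$ and $a_i^\infty$ any multiples of the period. For (i) there is an explicit criterion.

\begin{proposition}\label{crit}
Suppose that $\int d\mu_i(s)/\dist(s,t)=\infty$ whenever $t\in J_i$ has $\mu_i$-mass $a^\infty_{i+1}$ before it and $a^\infty_{i+2}$ after it. Then $v$ can be chosen so that every subsequence of $v/N$ has a further subsequence converging to a tripod map with a junction.
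\end{proposition}

The hypothesis holds for all side ratios if each $\mu_i$ is a point mass or has a density bounded below on an interval that supports it. This includes $q^{\mathrm{Volume}}$. When $g=0$ every junction is proper, so the subsequences are regular. When $g\ge1$ the only exception is an oval that one color touches just at isolated points.

\subsection{Asymptotics of the Christoffel--Darboux kernel}
The bundle $L^2(-A)\otimes K_\cR^{-1}$ has degree zero, so it has a flat Hermitian metric. For a local section $f$ of $L$ and a coordinate $z$, put $\|f\|=|f^2/dz|^{1/2}$. Then
\begin{equation}\label{flat}
\Delta\log\|f\|=2\pi\big(\operatorname{div}f-\tfrac12A\big).
\end{equation}
In global estimates we measure $dz$ with a fixed conformal metric. We put $\|\chi\|=|\chi f|/\|f\|$, and for $\xi\in E_z$,
\[
|\xi|_z=\max_l\|\xi_l\|e^{-v_l(z)},
\]
extended to the angles by continuity.

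Define a line bundle $\widehat L$ on $\hR$ as follows. On the sheet $u=v_l$ over a disc that misses a color other than $l$, its sections are the sections $f_l$ of $L(-A_l)$. Over $\Omega_i$, the two descriptions of the sheet $u>0$ are glued by $f_j=-f_k$. Over a special point $z_0$ we require $\|f_l\|e^{-v_l}=O(|z-z_0|^{-1/4})$. On a component of genus $\hat g$ this bundle has degree $\hat g-1$ and no sections. Its Cauchy kernel $\widehat R$ is therefore the classical quotient of theta functions and the prime form \cite{Fay}, and is zero between different components.

\begin{theorem}\label{main}
Let the sequence be regular, and remove arbitrarily small discs around the special points of $v^\infty$. The rest of $\cR$ is covered by finitely many fixed discs, each of which misses a color for large $N$. For large $N$ we have $H^0(E)=0$ and, uniformly on these discs,
\begin{equation}\label{bound}
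|\mathbf R(z,w)\xi|_z\le\frac{C\,|\xi|_w}{\dist(z,w)} .
\end{equation}
Moreover, if $l$ is one of the two colors allowed in the disc of $z$, and $i,j$ are those allowed in the disc of $w$, then
\begin{equation}\label{strong}
\Big\|\big(\mathbf R(z,w)\xi\big)_l-\widehat R(z_l,w_i)\xi_i-\widehat R(z_l,w_j)\xi_j\Big\|=o(1)\,\frac{e^{v_l(z)}|\xi|_w}{\dist(z,w)} .
\end{equation}
Here $z_l$ is the point over $z$ on the sheet $u=v_l$.
\end{theorem}

\begin{remark}\label{op}
In the first example of Section \ref{ex}, let $P$ be monic of degree $a_3$ with
\[
\oint P(z)\,z^{r-\lambda_1}\prod_{s=1}^{\lambda_3}(z+y_s)\,dz=0,\qquad 0\le r<a_3 .
\]
This says that $P\prod(z+y_s)$ is the third component of some $\mathbf R(\cdot,\infty)\xi$ with $\xi_2=0$. If the junction is a point $z_+$ and $b=((z-z_+)/(z-\bar z_+))^{1/4}$, then \eqref{strong} reads
\[
P(z)=e^{\int\log(z-t)\,d\sigma_3(t)}\Big(\tfrac12\big(b+b^{-1}\big)+o(1)\Big)
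\]
away from the limiting arc. This extends the polynomial asymptotics of \cite{BD} to irregular $y_s$ and unequal sides. For periodic weights we work throughout with scalar sections on the spectral curve, in the spirit of \cite{Ch}, and not with matrix polynomials.
\end{remark}

\subsection{Asymptotics of the inverse Kasteleyn matrix}
Put $h_x=U^{A/2-D(x)}$. The action at position $x$ is the function $u+h_x$ on $\hR$.

\begin{proposition}\label{geom}
Suppose $v$ has a proper junction. Let $\hat p\in\hR$ lie over a point $p$ that is either a non-special point of $\cR_0$ or a real point outside $J$. There is exactly one $x=x(\hat p)$ with $[x]=M$ for which the action has a critical point at $\hat p$, degenerate if $p$ is real. It satisfies $0<x_i<\lambda_i$, and the map $\hat p\mapsto x(\hat p)$ is injective.
\end{proposition}

The next theorem shows that non-real $\hat p$ give liquid points and real $\hat p$ give points of the arctic curve.

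Let $p_N\to p$ in $\overline{\cR_0}$, where $p$ is not special for $v^\infty$ and has a fixed neighborhood free of angles. Choose a sheet over this neighborhood, and local coordinates $z$ centered at $p_N$ that converge as $N\to\infty$. Subtract a constant from each $h_x$ so that $h_x(p_N)=0$, and fix the gauge by
\begin{equation}\label{gauge}
\sup_\cR\|\psi_n\|e^{h_n}=\sup_\cR\|\chi_m\|e^{-h_{m+\one}}=1 .
\end{equation}
By \eqref{flat}, both weighted norms are bounded below away from the inner ovals. Hence the $|\sK(e)|$ are bounded above and below.

Let $\Phi_n$ and $\Phi_m$ be holomorphic near $z=0$, vanish there, and have real parts $u+h_n$ and $u+h_{m+\one}$ up to constants. A sequence of pairs $(n,m)$ in the hexagon has \emph{type} $(d,c)$, with $c=\pm1$, if $|n-m|=o(N)$ and, for $\bullet=n,m$,
\[
\Phi_\bullet(z)/N\to cz^d/d\ \text{ near }0,\qquad \Phi_\bullet(N^{-1/d}Z)\to P_\bullet(Z)
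\]
for some polynomial $P_\bullet$. Let $V_+$ run from $\infty e^{-\ii\pi/d}$ through $1$ to $\infty e^{\ii\pi/d}$, and let $V_-$ be its mirror image in $\ii\mathbb R$. These two contours and $\ii\mathbb R$ are oriented upwards.

\begin{theorem}\label{local}
Let the sequence be regular.
\begin{itemize}
\item[(a)] If $p\in\cR_0$ and the type is $(2,1)$, then $\sK^{-1}(n,m)=G_{p_N}(n,m)+O(N^{-1/2})$.
\item[(b)] Let $p_N$ and the coordinates be real. Put $\varsigma=1$ if $\cR_0$ is the side $\im z>0$, and $\varsigma=-1$ otherwise. For the types $(3,1)$, $(4,1)$ and $(4,-1)$,
\[
\sK^{-1}(n,m)=G_{p}(n,m)+\frac{\varsigma}{N^{1/d}}\left(\frac{\psi_n\chi_m}{dz}(p_N)\,\frac1{(2\pi\ii)^2}\int_{\mathcal C}\int_{\mathcal C'}\frac{e^{P_m(Z)-P_n(W)}}{Z-W}\,dW\,dZ+o(1)\right),
\]
where $(\mathcal C,\mathcal C')$ is $(V_+,V_-)$, $(V_+-V_-,\ii\mathbb R)$ and $(\ii\mathbb R,V_--V_+)$, respectively.
\end{itemize}
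\end{theorem}

The integrals in (b) are those of the extended Airy and Pearcey kernels \cite{Joh,TW}. They apply at frozen boundaries ($p\in O_0$) and at the boundaries of smooth phases ($p$ on an inner oval).

At a frozen corner we pass to the point process. Let $\hat p$ lie over the gap between $J_2$ and $J_3$; the other gaps are symmetric. Place a particle at $m$ if the edge $(m,m+e_1)$ is absent. The particles on a line $m_1=\text{const}$ are the crossing points of the usual non-intersecting paths. Let $\Phi$ be the holomorphic action at $x(\hat p)$, in a real coordinate centered at $p$ with $\Phi'''(0)>0$, and put
\[
\delta=\big(2/\Phi'''(0)\big)^{1/3},\qquad r(m)=-\delta\,\Phi_m'(0),\qquad t(m)=-\tfrac12\delta^2\,\Phi_m''(0).
\]

\begin{corollary}\label{airy}
Assume (i). Then $\delta\asymp N^{-1/3}$. Given $t_1<\dots<t_l$, there are black vertices with $(r,t)\to(0,t_s)$. Record the particles on the line through the $s$th of them by the numbers $r(m)+t_s^2$. These $l$ point processes converge jointly, in the vague topology, to the extended Airy point process at times $t_1,\dots,t_l$.
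\end{corollary}

The coordinates $(r,t)$ absorb all irregularity of the weights. The curvature of the arctic curve plays no role, so inflection points as in \cite{BD} need no separate treatment. We do not study the interior of the facets, the turning points, or saddles that lie among the angles or at a special point.

\subsection{Overview of the rest of the paper}
Section \ref{s3} proves Proposition \ref{formula}. Section \ref{s4} proves Propositions \ref{exist} and \ref{crit}, and Section \ref{s5} proves Theorem \ref{main}. Section \ref{s6} contains Proposition \ref{geom} and the construction of contours. Theorem \ref{local} and Corollary \ref{airy} are proved in Section \ref{s7}.

\section{Proof of Proposition \ref{formula}}\label{s3}

The residues of the three forms $\omega_e$ at a white vertex $n$ cancel. So $\sum_m\sK(m,n)\chi_m$ is a section of $K_\cR\otimes L^{-1}(D(n))$, which has degree $g-2$. By \eqref{van},
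\begin{equation}\label{ker}
\sum_m\sK(m,n)\chi_m=0 .
\end{equation}

We claim that $\sum_mG_p(n,m)\sK(m,n')=\delta_{nn'}$. If $n\neq n'$, then $n_l>n'_l$ for some $l$. We may use $I_l$ in all three terms, and \eqref{ker} applies. If $n=n'$, the sum is $\sum_iI_i(\omega_{(n-e_i,n)};p)$, which is independent of $p$ by \eqref{ker}. Take $p$ in the gap between $J_3$ and $J_1$. The terms $i=1,3$ vanish. In the term $i=2$ the path makes a clockwise half turn around a pole of residue $-1$, which gives $1$.

By Riemann--Roch and \eqref{van}, $h^0(L)=M$ and $h^0(L(-A_l))=a_l$. Since $H^0(E)=0$, the space $H^0(L)$ is the direct sum of the three subspaces. This gives the decomposition, and it is real by uniqueness.

Let $F(m)$ be the right side of the asserted formula. It is defined whenever $m_l<\lambda_l$ for all $l$. By \eqref{ker} and the claim, $\sum_mF(m)\sK(m,n')=\delta_{nn'}$ for $n'$ in the hexagon, where the sum runs over all three neighbors of $n'$. A neighbor outside the hexagon has $m_i=-1$ for some $i$. Then $\chi_m$ has no poles on $J_i$, so every integral in $F(m)$ may start on $J_i$, and
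\[
F(m)=I_i\Big(\chi_m\big(\psi_n-\textstyle\sum_l\psi_n^{(l)}\big);p\Big)=0 .
\]
Thus $F$ is the $n$th row of $\sK^{-1}$. \qed

\section{Construction of the tripod map}\label{s4}

We use two consequences of (T1) and (T2). On an open set without color $k$ we have $v_i=-v_j$, hence
\begin{equation}\label{two}
\sigma_i+\sigma_j=\nu_k .
\end{equation}
Applying this twice on $\Omega_i$, and using that $\nu_j,\nu_k$ have disjoint supports, gives $\sigma_i=0$ on $\Omega_i$.

\subsection{Existence}
\begin{lemma}\label{compact}
Let $v^\epsilon$ satisfy (T1) almost everywhere and (T2) for measures $\nu_i^\epsilon\to\nu_i$. Suppose each $\nu_i$ lives on $J_i$ and is a sum of finitely many atoms and a measure with continuous potential, and that the three masses satisfy the strict triangle inequalities. Let $W$ be open. Suppose that near each compact subset of $W$, eventually, the $\nu_i^\epsilon$ vanish and $(\partial v_1^\epsilon)^2$ is holomorphic. Then a subsequence converges in $L^1$, and locally uniformly on $W$, to a continuous map satisfying (T1), (T2), and (T3) on $W$.
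\end{lemma}

\begin{proof}
The mass of $\sigma_i^\epsilon$ is half that of $\nu^\epsilon_j+\nu^\epsilon_k-\nu^\epsilon_i$. So along a subsequence $\sigma_i^\epsilon\to\sigma_i\neq0$, and $v_i^\epsilon$ minus its mean converges in $L^1$. Suppose the means are unbounded. By (T1), after relabeling, $v^\epsilon_1\to-\infty$ in measure, while $v_1^\epsilon+v_2^\epsilon$ and $v_1^\epsilon+v_3^\epsilon$ tend to $0$ in measure. Taking Laplacians in the limit gives $\sigma_1+\sigma_2=\nu_3$ and $\sigma_1+\sigma_3=\nu_2$. Then $\sigma_1=0$, a contradiction. So $v^\epsilon\to v$ in $L^1$.

Away from the atoms, each $v_i$ is locally a subharmonic function plus a continuous one. It is locally bounded because $v_i\ge-v_j$. Every point is then a Lebesgue point, so (T1) holds everywhere. Since $v_i=-\min(v_j,v_k)$, the function $v_i$ is also lower semicontinuous. At an atom of $\nu_i$, (T2) forces $v_i\to-\infty$. So $v_j=v_k=-v_i$ and $\sigma_i=0$ nearby, and $v$ is continuous there too.

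On compact subsets of $W$ the $v_i^\epsilon$ are uniformly bounded and subharmonic, hence bounded in $H^1$. The holomorphic differentials $(2\partial v_1^\epsilon)^2$ are therefore locally bounded, and a subsequence converges to some $Q$. The $v^\epsilon$ are thus locally uniformly Lipschitz. Where $v\ne0$ they are eventually harmonic by \eqref{two}, so their derivatives converge. This gives (T3).
\end{proof}

Let $\nu_i$ be finitely supported, with masses $\lambda_i$ satisfying the strict triangle inequalities. Smooth each atom symmetrically over a disc of radius $\epsilon$. Among $\tau$-invariant $H^1$ maps satisfying (T1), minimize
\[
\frac12\int_\cR|\nabla v_1|^2+\pi\sum_i\int v_i\,d\nu_i^\epsilon .
\]
Note that $|\nabla v_1|=|\nabla v_2|=|\nabla v_3|$ almost everywhere, and $\sum\lambda_iv_i\ge c|v|$ pointwise. By the Poincar\'e inequality the functional is coercive, so a minimizer exists.

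Let $\varphi\ge0$ be smooth and symmetric. Move each value $v(z)$ along the tripod a distance $t\varphi(z)$ towards the end where $v_i=-\infty$. This replaces $v_i$ by $v_i-t\varphi$ and raises $v_j,v_k$ by at most $t\varphi$. Minimality gives
\[
0\le-\int\nabla v_i\cdot\nabla\varphi+\pi\int\varphi\,d(\nu_j^\epsilon+\nu_k^\epsilon-\nu_i^\epsilon),
\]
which is (T2). Variations of the independent variable show, as usual, that the Hopf differential $(\partial v_1)^2$ is holomorphic off the supports. In both arguments symmetric variations suffice, because the minimizer is symmetric. Lemma \ref{compact} with $\epsilon\to0$ now gives a tripod map with $Q$ holomorphic off the atoms. At an atom of $\nu_i$ of mass $\beta$, the function $v_i-\frac\beta2\log|z|$ is harmonic, so $Q$ has a double pole.

\subsection{Structure}
In this subsection $v$ is a tripod map. We let $W$ be the complement of the atoms if $Q$ is meromorphic, and $W=\cR\setminus J$ otherwise. We have $Q\not\equiv0$, since by (T2) $v$ is not constant.

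\begin{lemma}\label{sectors}
Near a zero of $v$ in $W$ there are a coordinate $\zeta$ and an integer $\ell\geq2$ with $|v|=|\re\zeta^{\ell/2}|$. Each of the $\ell$ sectors has one color, and neighboring sectors have different colors.
\end{lemma}

\begin{proof}
Take a small square in a coordinate with $Q=dw^2$. On a component of $\{v\neq0\}$ we have $|v|=\pm\re w+c$, so the component is the whole part of the square where this function is positive. The zero set in the square is therefore a vertical band, possibly empty or a line. If a component of color $i$ bordered a band of positive width, or another component of color $i$, then $v_i$ would not be subharmonic. Hence the interior of the zero set is open and closed in $W\setminus\{Q=0\}$, and so is empty. This proves the lemma where $Q\ne0$. Around a zero $z_0$ of $Q$ with $v(z_0)=0$, continuation gives $|v|=|\re\int_{z_0}\sqrt Q|$.
\end{proof}

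\begin{lemma}\label{planar}
\begin{itemize}
\item[(a)] Every component of $\Omega_i\cap\overline{\cR_0}$ meets $J_i$.
\item[(b)] A special point in $\cR_0$ has $\ell=3$. Around a real special point in $W$ the colors are $(j,i,k,i)$ or $(i,j,k,i,k,j)$.
\item[(c)] Suppose there is a junction. Join it to each $J_l$ by a simple path $\gamma_l$ in $\Omega_l$. Then color $k$ is absent from the region between $\gamma_i$ and $\gamma_j$, and there is no other junction.
\end{itemize}
\end{lemma}

\begin{proof}
On $\Omega_i\setminus J_i$ the function $v_i$ is superharmonic, so (a) is the minimum principle.

For (b), embed $\overline{\cR_0}$ in the sphere and attach a thin collar to each $J_l$ from outside. By (a), the union of $\Omega_l\cap(\cR_0\cup J_l)$ with its collar is connected. If two sectors at $z_0$ have color $i$, there is a Jordan curve through $z_0$ and these two sectors that otherwise lies in this set. The other two collars can be joined without meeting the curve. So all sectors of colors $j,k$ lie on one side of it. Hence no color repeats at a point of $\cR_0$. At a real point, only the first and last sector of the half disc can share a color. By symmetry the real axis cannot separate two sectors, so it bisects two. This leaves the stated patterns.

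For (c), a path in $\Omega_k$ from that region to $J_k$ would have to cross $\gamma_i\cup\gamma_j$.
\end{proof}

These lemmas and \eqref{two} complete the proof of Proposition \ref{exist}. They also describe $\hR$.

If there is no junction, $u$ has a single-valued branch on $\cR_0$, and by reflection on $\cR$. Then $\hR$ is two copies of $\cR$.

If there is a junction, a branch of $u$ continued around it equals in turn $v_1,-v_2,v_3,-v_1$. So $O_0$ has a connected lift, along which the charges $\Delta u/\pi$ are, in order,
\begin{equation}\label{six}
A_1,\ -A_2,\ A_3,\ -A_1,\ A_2,\ -A_3 .
\end{equation}
A point junction gives two branch points, genus $2g$, and $2g$ lifts of inner ovals. An oval junction gives no branch points, genus $2g-1$, and $2g-1$ such lifts. In all cases,
\begin{equation}\label{count}
\text{a component of $\hR$ of genus $\hat g$ contains exactly $\hat g$ lifts of inner ovals.}
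\end{equation}

\subsection{Proof of Proposition \ref{crit}}
Call finitely supported measures \emph{generic} if no signed sum of all their atoms is zero. Their tripod maps have a junction, since otherwise the charges of a global branch of $u$ would add up to zero. We claim that for generic measures close to $(\mu_i)$ the junction stays a fixed distance away from $O_0$.

Suppose not. Take generic $\nu_i\to\mu_i$ with junctions $z_+\to z_0\in O_0$. In a real coordinate near $z_0$, the function
\[
F=\frac{\sqrt Q/dz}{\sqrt{(z-z_+)(z-\bar z_+)}}
\]
is single-valued and meromorphic. By \eqref{six} its residues have one sign, and their sizes are $\nu(\{\alpha\})/(2|\alpha-z_+|)$, where $\nu=\sum\nu_i$. Let $\varphi\ge0$ be a cutoff equal to $1$ near $z_0$. By the Cauchy--Green formula,
\[
\int\frac{\varphi\,d\nu(s)}{|s-z_+|}=\frac2\pi\Big|\int F\,\bar\partial\varphi\Big|\le C\|\nabla v_1\|_{L^1}\le C' .
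\]
So $\int d\mu_i(s)/\dist(s,z_0)<\infty$ for each $i$. In particular $z_0$ is not an atom.

Outside a shrinking disc around $z_0$, the function $u$ has a single-valued branch. A subsequential limit of it is bounded near $z_0$ by Lemma \ref{compact}, so it has no charge at $z_0$. Its charges follow \eqref{six} once around $O_0$, starting from $z_0$, and they must sum to zero. The triangle inequalities rule out $z_0\notin J$. If $z_0\in J_1$, say, with masses $\beta'$ before and $\beta''$ after it, then $\beta''-\beta'=a_3^\infty-a_2^\infty$. Hence $\beta'=a_2^\infty$ and $\beta''=a_3^\infty$, contrary to the hypothesis. This proves the claim.

By the claim, $\sqrt Q$ changes sign along every curve parallel and close to $O_0$ that avoids its zeros. This property passes to limits and implies the existence of a junction. Now obtain $v$ from Lemma \ref{compact} as a limit of generic perturbations of the masses of $A_i$, and apply that lemma again to $v/N$. \qed

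\section{Proof of Theorem \ref{main}}\label{s5}

We give $E$ and $\pr_*\widehat L$ frames whose transition matrices have a common limit, and we show that the limit bundle has no sections.

\subsection{Ordinary charts}
We need a finite symmetric cover of $\cR$, independent of $N$. It consists of one disc around each special point of $v^\infty$ and of \emph{ordinary} discs, whose closures contain no such point. An ordinary disc has a label $(i,j)$ and misses color $k$ for large $N$. On an overlap of labels $(i,j)$ and $(i,k)$ we require $v_i\to-\infty$ locally uniformly.

In case (ii) such a cover exists by Lemma \ref{sectors}. In case (i), take the paths $\gamma_l$ of Lemma \ref{planar} for $v^\infty$. If the junction is an oval, start $\gamma_l$ at a point of color $l$. The function $v_l/N$ is subharmonic near $\gamma_l$. By Hartogs' lemma, $v_l\le-cN$ in a fixed neighborhood of $\gamma_l$, outside a small disc around a point junction. In that disc $Q$ has one simple zero, which is a junction of $v$, and the coordinates given by Lemma \ref{sectors} for $v/N$ converge. So the same paths, adjusted in that disc, serve for $v$. By Lemma \ref{planar}(c) we may label small discs by the three regions, with different labels overlapping only near the $\gamma_l$.

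A disc labeled $(i,j)$ contains no point of $A_k$, so $E=L(-A_i)\oplus L(-A_j)$ there. Also $\sigma_i=\sigma_j=0$ by \eqref{two}. By \eqref{flat} and (T2), there are frames $s_i,s_j$ of the two summands with
\[
\|s_i\|=e^{v_i},\qquad\|s_j\|=e^{v_j}.
\]
We use $(f_i/s_i,f_j/s_j)$ as coordinates on both $E$ and $\pr_*\widehat L$. Since $v_k=\max(v_i,v_j)$, their Euclidean norm is comparable to $|f|_z$. On an overlap of $(i,j)$ and $(i,k)$, in $E$,
\[
\frac{f_k}{s_k}=-\frac{s_j}{s_k}\frac{f_j}{s_j}-\frac{s_i}{s_k}\frac{f_i}{s_i}.
\]
Apart from the change of coordinate, $|s_j/s_k|=1$ and $|s_i/s_k|=e^{2v_i}\to0$. Dropping the last term gives the transition of $\pr_*\widehat L$.

\subsection{Local parametrices}
At a special point write $|v|=N|\re\zeta^{\ell/2}|$. Off the rays separating the other two colors, $v_l=N\re\phi_l$ with $\phi_l=\pm\zeta^{\ell/2}$. We use entire functions $\mathbf y_l:\mathbb C\to\mathbb C^2$ with sum zero, with $\det(\mathbf y_1,\mathbf y_2)$ a non-zero constant, and growing like $e^{\phi_l}$ off those rays. By Lemma \ref{planar}(b) there are three cases, and the last two occur only in (ii).

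For $\ell=3$, take $\mathbf y_l=(y_l,y_l')$ with $y_l=\omega^l\Ai((3/2)^{2/3}\omega^l\zeta)$ and $\omega=e^{2\pi\ii/3}$, suitably labeled. Then $y_l\sim c_l\zeta^{-1/4}e^{\phi_l}$ and $y_l'\sim\phi_l'y_l$.

For $\ell=4$, take
\[
\mathbf y_i=(e^{\zeta^2},0),\qquad
\mathbf y_j=\big(-\tfrac12e^{\zeta^2}\operatorname{erfc}(\sqrt2\zeta),\,e^{-\zeta^2}\big),\qquad \mathbf y_k=-\mathbf y_i-\mathbf y_j .
\]

For $\ell=6$, we use the Hastings--McLeod Riemann--Hilbert problem at parameter $0$, which is solvable; see \cite{CK}. Its solution consists of entire columns $\mathbf p_1,\mathbf p_2$ with determinant $1$ and the following property. The matrix equal to $(\mathbf p_1,\mathbf p_2)$ for $|\arg(\pm\zeta)|<\pi/6$, to $(\mathbf p_1+\mathbf p_2,\mathbf p_2)$ in the remaining upper sector, and to $(\mathbf p_1,\mathbf p_1+\mathbf p_2)$ in the remaining lower sector, is
\[
(I+O(1/\zeta))\operatorname{diag}(e^{-4\ii\zeta^3/3},e^{4\ii\zeta^3/3}).
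\]
The triple $(\mathbf p_1+\mathbf p_2,-\mathbf p_2,-\mathbf p_1)$ decays in the cyclic pattern $(2,1,2,3,1,3)$. After rotating and rescaling $\zeta$, this is the required one.

For even $\ell$ we thus have $\mathbf y_l=(\mathbf b+o(1))e^{\phi_l}$, where $\mathbf b$ is $\pm(1,0)$ on one sheet and $\pm(0,1)$ on the other. Let $s$ be a local section of $L$ with $\|s\|=1$. Define coordinates $\mathbf c\in\mathbb C^2$ on $E$ by
\[
f_l=s\;\mathbf y_l(N^{2/\ell}\zeta)\cdot\Lambda\mathbf c ,
\]
where $\Lambda=\operatorname{diag}(N^{1/6},N^{-1/6})$ for $\ell=3$ and $\Lambda=I$ otherwise. Replacing each $\mathbf y_l$ by its leading term gives coordinates on $\pr_*\widehat L$. On overlaps with ordinary discs, the transition matrices of the two bundles are bounded, have bounded inverses, and differ by $o(1)$.

\subsection{The limit has no sections}
Along a subsequence all transition matrices converge. They define a bundle $E_\infty=\pr_*\widehat L_\infty$, where $\widehat L_\infty$ lives on the double cover of $v^\infty$. The real structure of $E$ preserves $|\cdot|_z$. Its matrices are therefore bounded, by the maximum principle in the special discs, and we may assume they converge too.

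Let $\alpha$ be a real section of $\widehat L_\infty$, written in the coordinates $f_l/s_l$. The expressions $\alpha^2dz$ agree on overlaps up to constants of modulus one. At a branch point, $\alpha^2d\zeta=O(\zeta^{-1/2})\,d\zeta$ is holomorphic in $\zeta^{1/2}$. So on a component of genus $\hat g$, either $\alpha\equiv0$ or $\alpha^2dz$ has exactly $2\hat g-2$ zeros.

We claim that $\widehat L_\infty$ is non-orientable over every lift of an inner oval $O$. If $O$ is not a junction, then on each of its two lifts $\widehat L_\infty$ is a limit of the non-orientable bundles $L|_O$. If $O$ is a junction, going around $O$ exchanges the sheets. The monodromy of the real bundle $E_\infty$ is then antidiagonal, with signs $\epsilon_1,\epsilon_2$. The bundle $\det E=L^2(-A)$ is orientable over $O$, hence so is $E_\infty$. So $\epsilon_1\epsilon_2=-1$, and this is the monodromy of $\widehat L_\infty$ along the lift.

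By \eqref{count}, $\alpha$ has at least $\hat g$ zeros, so $\alpha^2dz$ has at least $2\hat g$. Hence $\alpha\equiv0$, and $H^0(E_\infty)=0$. For large $N$ the bundle $\widehat L$ has the same degree and the same orientability, so it has the properties stated before the theorem.

\subsection{Conclusion}
Shrink the discs slightly. For a section $f$ of $E$ with at most a simple pole at $w$, let $\mathcal N(f)$ be the supremum over all discs of $\dist(z,w)$ times the norm of the coordinate vector of $f$. We claim that for large $N$,
\[
\mathcal N(f)\le C\,|\operatorname{Res}_wf| ,
\]
with the residue measured in the frames. Otherwise take $f_N$ with $\mathcal N(f_N)=1$, poles $w_N\to w$, and residues tending to zero. By Montel's theorem, along a subsequence $f_N$ converges away from $w$ and $(z-w_N)f_N$ converges near $w$. The limit is a non-zero holomorphic section of $E_\infty$, which is impossible.

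The claim gives $H^0(E)=0$ and \eqref{bound}. It applies equally to $\pr_*\widehat L$. Along any subsequence as above, both Cauchy kernels converge in the frames to the unique Cauchy kernel of $E_\infty$. This is \eqref{strong}. \qed

\section{Preliminaries to the saddle point analysis}\label{s6}

\subsection{Critical points}
\begin{lemma}\label{harnack}
Let $\nu\ne0$ be a signed measure on $J$ of total mass zero, with constant sign on each $J_i$. Then $U^\nu$ has no critical point in $\cR_0$ and no degenerate critical point on the real locus outside $J$. If it has a critical point in the gap between $J_j$ and $J_k$, then $\nu$ is non-zero with the same sign on these two arcs. That point is a minimum along the gap when the sign is negative.
\end{lemma}

\begin{proof}
If $\nu$ has $P$ atoms, $\partial U^\nu$ has $2g-2+P$ zeros. There are two on each inner oval, and one in each of the $P-2$ intervals of $O_0$ between atoms of equal sign. So there are no others, and all are simple.

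For general $\nu$, approximate and use Hurwitz's theorem. The two zeros on an inner oval cannot merge, because $U^\nu$ has a maximum and a minimum there. Finally, unless $\nu$ is non-zero with the same sign on $J_j$ and $J_k$, it is a positive mixture of dipoles $\delta_\alpha-\delta_\beta$ whose potentials are strictly monotone in the same direction along that gap.
\end{proof}

\begin{proof}[Proof of Proposition \ref{geom}]
If $[x]=[x']=M$, then $h_x-h_{x'}$ is a potential as in Lemma \ref{harnack}, of total variation comparable to $|x-x'|$. By that lemma and weak compactness, the following maps from the plane $[x]=M$ to $\mathbb R^2$ are bi-Lipschitz, uniformly in $N$:
\begin{equation}\label{bilip}
x\mapsto\partial h_x(p)\quad(p\in\cR_0),\qquad\qquad x\mapsto(h_x'(p),h_x''(p))\quad(p\text{ real}).
\end{equation}
They are therefore bijective, which defines $x(\hat p)$.

Now count the zeros of $\partial(u+h_x)$ on $\hR$. If it has $P$ poles, it has $2\hat g-2+P$ zeros. Let $D_i$ be the part of $D(x)$ on $J_i$. By \eqref{six}, the residues along the lift of $O_0$ are
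\[
A_1-D_1,\ -D_2,\ A_3-D_3,\ -D_1,\ A_2-D_2,\ -D_3 .
\]
They have $b\le6$ sign changes, and $b\le4$ unless $0<x_i<\lambda_i$ for all $i$. The action has an extremum in each of the $P-b$ intervals between poles of equal sign, and two extrema on each of the $\hat g$ lifts of inner ovals.

Two more zeros are forced. For a point junction they are the branch points. For an oval junction, choose three zeros of $v$ on the oval, between the starting points of the $\gamma_l$. The lift passes through each of them twice, with the same value of the action both times. So the action has at least four extrema on that lift.

This leaves at most $b-4\le2$ further zeros. A non-real critical point together with its conjugate uses two of them, and so does a degenerate real one. Hence $b=6$, and there is only one such $\hat p$ for a given $x$.
\end{proof}

\begin{remark}\label{gap}
Assume (i) and let $\hat p$ lie over a gap. No limit of the actions divided by $N$ is constant, since its charges on the two lifts of $J_i$ differ by $\mu_i$. By the count above, a fixed neighborhood of $\hat p$ contains at most two zeros if $b=6$, and at most one if $b\le4$. Hurwitz's theorem now gives two facts. First, $|\Phi'''(0)|\asymp N$ at $x(\hat p)$. Second, $x(\hat p)$ is at distance at least $cN$ from the boundary of the hexagon, since a boundary point within $o(N)$ would also have two zeros near $\hat p$. In the same way, $|\Phi''(0)|\asymp N$ when $p\in\cR_0$.
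\end{remark}

\subsection{Contours}
Let $D^\infty$ be a weak limit of $D(n)/N$ for vertices $n$ of the hexagon, so that $0\le D^\infty\le\mu:=\sum\mu_i$. Let $h$ be $U^{\mu/2-D^\infty}$ plus a constant, and put
\[
S_l=v_l^\infty+h,\qquad T_l=v_l^\infty-h .
\]
These functions are continuous with values in $[-\infty,\infty]$. Indeed, the non-atomic parts of $D^\infty$ and $\mu-D^\infty$ have upper semicontinuous potentials with a continuous sum. By (T2), $S_k$ and $T_k$ are subharmonic off $J_i\cup J_j$. By (T1),
\begin{equation}\label{dual}
\min(S_i,S_j)=-T_k,\qquad \min(T_i,T_j)=-S_k,\qquad S_i+T_j\ge0 .
\end{equation}

A \emph{network} is a triple $\zeta=(\zeta_1,\zeta_2,\zeta_3)$ of real one-chains in $\overline{\cR_0}$ with $\partial\zeta_r=\beta-\beta_r$, where $\beta$ is a common zero-chain and $\beta_r$ is supported on $J_r$. Fix a level $s\in\mathbb R$. A pair $(z,l)$ with $S_l(z)<s$ is \emph{drained} if there are chains $\zeta_r\subset\{S_r<s\}$ with
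\[
\partial\zeta_r=\beta-\beta_r+\delta_{rl}\,z,\qquad r=1,2,3 .
\]

\begin{lemma}\label{drain}
Every pair $(z,l)$ with $z\in\overline{\cR_0}$ and $S_l(z)<s$ is drained. The same holds with $T$ in place of $S$.
\end{lemma}

\begin{proof}
Being drained depends only on the component of $\{S_l<s\}$ containing $z$. It holds for $z\in J_l$. If $(z,i)$ and $(z,j)$ are drained and $S_k(z)<s$, then $(z,k)$ is drained by minus the sum of the two systems of chains.

Let $F(z)$ be the minimum of $s$ and of the values $S_l(z)<s$ with $(z,l)$ not drained. Extend $F$ to $\cR$ by symmetry. It is continuous. We claim that it is superharmonic near each point $z_0$ with $F(z_0)<s$.

Suppose first that all three $S_l(z_0)$ are less than $s$. Then at least two labels are not drained. If these are exactly $i$ and $j$, then $z_0\notin J_i\cup J_j$ and $F=-T_k$ near $z_0$. If none is drained, then $z_0\notin J$ and $F=\min_k(-T_k)$.

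Otherwise only one value $S_i(z_0)$ is less than $s$. Then $z_0$ has color $i$ and $z_0\notin J_i$. Near $z_0$ we have $F=S_i=-T_j=-T_k$, and at least one of $T_j,T_k$ is subharmonic there. This proves the claim.

If $\min F<s$, the minimum principle makes $F$ constant. The cases above show that $F=-T_k$ near $J_k$. So $T_k$ is constant there, and $D^\infty$ vanishes on $J_k$ for each $k$. This is impossible, as $D^\infty$ has mass $[a^\infty]$. The proof for $T$ is the same, with $\mu-D^\infty$ in place of $D^\infty$.
\end{proof}

The sublevel sets are open. So the chains may be taken piecewise smooth, in general position, away from the special points, and inside $\cR_0$ except at $z$ and the $\beta_r$.

\subsection{The double integral}
\begin{lemma}\label{double}
Assume $H^0(E)=0$. Let $\zeta$ be a network that avoids the angles, except possibly at the $\beta_l$. Let $\kappa:\overline{\cR_0}\to\mathbb R^3$ be piecewise constant with $[\kappa]$ constant, and with $\kappa_l=0$ near $\beta_l$ and near the angles in $J_l$. Extend $\kappa$ to $\cR$ by symmetry. Suppose that there is exactly one crossing of some $\zeta_l$ with a jump of the corresponding $\kappa_l$, that it occurs at $z_*$, and that $\kappa_l$ increases by one there. Then
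\[
\sK^{-1}(n,m)=G_{z_*}(n,m)-\frac1\pi\im\sum_l\int_{\zeta_l}\chi_mq_l,\qquad
q(z)=-\frac1{2\pi\ii}\int\mathbf R(z,w)\,(\kappa_+-\kappa_-)\,\psi_n(w).
\]
The last integral runs over the jump curves of $\kappa$, with $+$ denoting their left side.
\end{lemma}

\begin{proof}
The triple $q_l=[\kappa]\psi_n^{(l)}-\kappa_l\psi_n$ is a piecewise holomorphic section of $E$. It equals the stated integral by the Plemelj formula and $H^0(E)=0$. Put
\[
\Lambda_l(p)=[\kappa]\,I_l(\chi_m\psi_n^{(l)};p)-\kappa_l(p)\,G_p(n,m).
\]
Then $\Lambda_l=0$ on $\beta_l$, and $\sum_l\Lambda_l=-[\kappa]\sK^{-1}(n,m)$ by Proposition \ref{formula}. Also
\[
d\Lambda_l=\tfrac1\pi\im(\chi_mq_l)-G\,d\kappa_l .
\]
Integrate over $\zeta_l$ and sum over $l$. This gives the formula with $\sK^{-1}$ multiplied by $[\kappa]\deg\beta$. That factor equals $\sum_l\int_{\zeta_l}d\kappa_l=1$.
\end{proof}

A second network $\eta$ produces such a function $\kappa$. The vectors $e_l^*=e_{l+1}-e_{l+2}$ sum to zero, so $\sum\eta_l\otimes e_l^*$ has boundary only on $J$. Fill in the inner ovals to obtain a disc. There is then a function $\kappa$ that is constant off $\eta$ and jumps by $e_l^*$ across $\eta_l$. Its coordinate sum is constant. The component $\kappa_l$ does not jump across $\eta_l$, so it is constant along $J_l$, and we normalize it to vanish there. If $\eta$ contains a real segment free of angles, we first push that segment slightly out of $\cR_0$. On $\overline{\cR_0}$ this alters the boundary values of $\kappa$ only along the segment.

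\section{Proof of Theorem \ref{local} and Corollary \ref{airy}}\label{s7}

\subsection{Proof of Theorem \ref{local}}
It suffices to argue along subsequences. So assume that $D(n)/N\to D^\infty$, and normalize $h(p)=0$. Let $(i,j)$ label an ordinary disc containing $p$, with $u=v_i$ on the chosen sheet. Put $s=v_i^\infty(p)$. Near $p$,
\[
S_i-s=-(T_j+s)=c\re(z^d)/d .
\]
Fix a small $r_0>0$ and put $\delta=N^{-1/d}$. We choose polygonal arcs $\zeta_i^0$ and $\eta_j^0$ near $p$. In part (b) they are listed for $\varsigma=1$, and we take mirror images for $\varsigma=-1$.
\[
\begin{array}{c|l|l}
\text{type}&\ \zeta_i^0&\ \eta_j^0\\ \hline
(2,1)&-\ii r_0,\ \ii r_0&-r_0,\ r_0\\
(3,1)&-r_0,\ \delta,\ r_0e^{\ii\pi/3}&r_0e^{2\pi\ii/3},\ -\delta,\ r_0\\
(4,1)&r_0e^{3\pi\ii/4},\ -\delta,\ \delta,\ r_0e^{\ii\pi/4}&\ii r_0,\ 0,\ r_0\\
(4,-1)&-r_0,\ 0,\ \ii r_0&r_0e^{3\pi\ii/4},\ -\delta,\ \delta,\ r_0e^{\ii\pi/4}
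\end{array}
\]
On these arcs $S_i\le s+o(1)$ and $T_j\le-s+o(1)$, respectively. At their endpoints the inequalities hold with a fixed margin. By Lemma \ref{drain} we complete the arcs to networks $\zeta$ and $\eta$ by adding chains on which
\begin{equation}\label{far}
S_l<s-c_0\ \text{ on }\zeta_l,\qquad T_l<-s-c_0\ \text{ on }\eta_l ,
\end{equation}
for some $c_0>0$. The added chains are independent of $N$, except for short pieces joining them to the endpoints. Call them the \emph{far} parts.

By \eqref{dual}, $\zeta_l$ and $\eta_{l'}$ with $l\ne l'$ can meet only within $\zeta_i^0$ and $\eta_j^0$. Hence $\kappa_l=0$ at $\beta_l$. Moreover, the only crossing in Lemma \ref{double} is that of $\zeta_i^0$ with a jump of $\kappa_i$ caused by $\eta_j^0$. We choose the sign of $\eta$ so that this jump is $+1$. The crossing point is $p_N$ in (a). In (b) it is a real point near $p$, so $G_{z_*}=G_p$. Real segments of $\zeta$ contribute nothing to the imaginary part in Lemma \ref{double}.

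By \eqref{gauge} and (T1),
\[
\|\chi_m\|e^{v_l}\le e^{v_l+h_{m+\one}},\qquad |\psi_ne_l^*|_w=\|\psi_n\|e^{v_l}\le e^{v_l-h_n}.
\]
Divided by $N$, these exponents converge to $S_l$ and $T_l$, locally uniformly away from the angles. Near $J_l$ they are subharmonic up to a bounded term, so Hartogs' lemma gives the corresponding upper bounds at the ends of the chains. The factor $1/\dist(z,w)$ is integrable by general position. By \eqref{bound} and \eqref{far}, every term of the double integral that involves a far part is $O(e^{-c_0N/2})$.

It remains to treat the local term. In the chart $(i,j)$, the vector $\pm\psi_ne_j^*$ has coordinates $(\psi_n/s_i,0)$. By \eqref{bound} and Cauchy's estimates,
\[
\mathbf R(z,w)=\frac{I+O(|z-w|)}{w-z}\,dw
\]
in this chart. By \eqref{gauge},
\[
\chi_m(z)s_i(z)\,\frac{\psi_n(w)}{s_i(w)}=B(z,w)\,e^{\Phi_m(z)-\Phi_n(w)}\,dz ,
\]
where $B$ is holomorphic and uniformly bounded near $(0,0)$, and $B(0,0)=(\psi_n\chi_m/dz)(p_N)$. The definition of type gives, for $|z|\le r_0$,
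\[
\Phi_\bullet(z)=Ncz^d(1+o(1))/d+O\Big(\sum_{1\le l<d}|z/\delta|^l\Big).
\]
So on the local arcs the exponential is at most $Ce^{-c_1N(|z|^d+|w|^d)}$ for some $c_1>0$.

In case (a) the local term is therefore $O(N^{-1/2})$.

In case (b), the non-real parts of $\eta_j^0$ and their mirror images approach $\delta\mathcal C'$. With the orientation of $\mathcal C'$, the jump $\kappa_{i,+}-\kappa_{i,-}$ equals $-1$. Likewise, $\frac1\pi\im\int_{\zeta_i^0}$ becomes $\frac{\varsigma}{2\pi\ii}\int$ over a contour approaching $\delta\mathcal C$. The local contribution to $\sK^{-1}$ is thus
\[
\frac{\varsigma}{(2\pi\ii)^2}\iint B(z,w)\,e^{\Phi_m(z)-\Phi_n(w)}\,\frac{1+O(|z-w|)}{z-w}\,dw\,dz .
\]
Put $z=\delta Z$ and $w=\delta W$, and use dominated convergence. \qed

\subsection{Proof of Corollary \ref{airy}}
By Remark \ref{gap}, $\delta\asymp N^{-1/3}$ and $x(\hat p)$ is at distance at least $cN$ from the boundary. By \eqref{bilip}, the required vertices exist, and all vertices with bounded $(r,t)$ lie within $O(N^{2/3})$ of $x(\hat p)$. A step $e_2-e_3$ along a line changes $t$ by $O(\delta^2)$. By Lemma \ref{harnack} it changes $r$ by an amount of order $\delta$, with a fixed sign.

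The particles are determinantal with kernel
\[
\mathcal K(m,m')=\delta_{mm'}-\sK(m',m'+e_1)\,\sK^{-1}(n,m'),\qquad n=m+e_1 .
\]
Let $(r,t)$ and $(r',t')$ be the limiting coordinates of $m$ and $m'$. Along a subsequence, choose the coordinate so that $\Phi/N\to z^3/3$. This changes $(r,t)$ only by $o(1)$. Theorem \ref{local}(b) then applies, with
\[
P_n(W)=W^3/3-tW^2-rW,\qquad P_{m'}(Z)=Z^3/3-t'Z^2-r'Z .
\]
Call the normalized double integral $\mathcal A$.

\emph{The term $G_p$.} Since $p$ lies between $J_2$ and $J_3$, $G_p(n,m')$ vanishes if $m_2>m_2'$ or $m_3>m_3'$. So for $m_1\le m_1'$ it vanishes unless $m=m'$, and in that case it cancels $\delta_{mm'}$.

Let $m_1>m_1'$, so that $t\neq t'$. We may take $\mu_*$ on $J_1$. Put $H=h_{m'+\one}-h_n$, so that $|\psi_n\chi_{m'}|\le e^H$. Every limit of $H/N^{2/3}$ is a non-zero potential as in Lemma \ref{harnack}, with a critical point at $p$. Hence the positive charges of $H$ all lie on $J_1$, and $t>t'$.

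In $G_p=I_1(\psi_n\chi_{m'};p)$, leave $p$ vertically for a short fixed distance. At the end of this segment, $H\le-cN^{2/3}$. The descending gradient lines of $H$ through a small transversal there carry flux at least $cN^{2/3}$, and almost all of them end on $J_1$. Since $\int_\cR|\nabla H|\le CN^{2/3}$, the coarea formula shows that one of them has bounded length. Its contribution is $O(e^{-cN^{2/3}})$. The vertical segment gives a Gaussian integral:
\[
G_p(n,m')=-\varsigma\,\delta\left(\frac{\psi_n\chi_{m'}}{dz}(p)\,\frac{e^{-(r-r')^2/4(t-t')}}{\sqrt{4\pi(t-t')}}+o(1)\right).
\]

\emph{The kernel.} As $p\in O_0$, we have $\|\psi_n(p)\|\asymp1$. After conjugating by $\psi_n(p)$,
\begin{equation}\label{K}
\mathcal K(m,m')=\delta\,\varpi(m')\left(\mathcal A-\mathbf 1_{t>t'}\frac{e^{-(r-r')^2/4(t-t')}}{\sqrt{4\pi(t-t')}}\right)+o(\delta),\qquad
\varpi(m)=-\varsigma\,\frac{\omega_{(m,m+e_1)}}{dz}(p).
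\end{equation}
Shift $Z$ by $t'$ and $W$ by $t$, as in \cite{Joh}. Up to conjugation by $e^{2t^3/3+rt}$, the bracket becomes
\[
\Big(\mathbf 1_{t\le t'}\int_0^\infty-\mathbf 1_{t>t'}\int_{-\infty}^0\Big)e^{y(t-t')}\Ai(r+t^2+y)\Ai(r'+t'^2+y)\,dy ,
\]
which is the extended Airy kernel.

\emph{The factor $\varpi$.} We use the degenerate form of Fay's identity \cite[Proposition 2.10]{Fay}; see also \cite{BCT}. It states that
\[
\omega_e=2\partial U^{\delta_\alpha-\delta_{\alpha'}}+\vartheta_f-\vartheta_{f'} .
\]
Here $\alpha,\alpha'$ are the poles of residue $+1,-1$, and $f,f'$ are the faces on the two sides of $e$. The holomorphic form $\vartheta_f$ has as coefficients the logarithmic derivatives of $\theta$ at a real point depending on $f$, so it is uniformly bounded.

Consecutive edges on a line share a face, so the terms $\vartheta$ telescope. Hence the sum of $\delta\varpi$ over any run of consecutive sites equals the absolute change of $r$ along the run, up to $O(\delta)$. The measures $\sum_m\delta\,\varpi(m)\,\delta_{r(m)}$ are thus locally bounded in total variation and converge to Lebesgue measure. By \eqref{K}, all correlation measures converge to those of the extended Airy process. Hadamard's inequality controls their growth, so the point processes converge. \qed

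\begin{thebibliography}{99}
\bibitem{AH} A. Aggarwal and J. Huang, \emph{Edge statistics for lozenge tilings of polygons, II: Airy line ensemble}, Forum Math. Pi 13 (2025), e2.
\bibitem{BD} A. Barhoumi and M. Duits, \emph{The $q^{\mathrm{Volume}}$ lozenge tiling model via non-Hermitian orthogonal polynomials}, arXiv:2504.17042.
\bibitem{BB} T. Berggren and A. Borodin, \emph{Geometry of the doubly periodic Aztec dimer model}, arXiv:2306.07482.
\bibitem{BGK} M. Bertola, A. Groot and A. B. J. Kuijlaars, \emph{Critical measures on higher genus Riemann surfaces}, arXiv:2207.02068.
\bibitem{BoB} A. I. Bobenko and N. Bobenko, \emph{Dimers and M-curves: limit shapes from Riemann surfaces}, arXiv:2407.19462.
\bibitem{BCT} C. Boutillier, D. Cimasoni and B. de Tili\`ere, \emph{Minimal bipartite dimers and higher genus Harnack curves}, arXiv:2112.12622.
\bibitem{BT} C. Boutillier and B. de Tili\`ere, \emph{Fock's dimer model on the Aztec diamond}, arXiv:2405.20284.
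\bibitem{Ch} C. Charlier, \emph{Doubly periodic lozenge tilings of a hexagon and matrix valued orthogonal polynomials}, arXiv:2001.11095.
\bibitem{CDKL} C. Charlier, M. Duits, A. B. J. Kuijlaars and J. Lenells, \emph{A periodic hexagon tiling model and non-Hermitian orthogonal polynomials}, Comm. Math. Phys. 378 (2020).
\bibitem{CJ} S. Chhita and K. Johansson, \emph{Domino statistics of the two-periodic Aztec diamond}, Adv. Math. 294 (2016).
\bibitem{CK} T. Claeys and A. B. J. Kuijlaars, \emph{Universality of the double scaling limit in random matrix models}, Comm. Pure Appl. Math. 59 (2006).
\bibitem{CTV} M. Conti, S. Terracini and G. Verzini, \emph{A variational problem for the spatial segregation of reaction-diffusion systems}, Indiana Univ. Math. J. 54 (2005).
\bibitem{DKMVZ} P. Deift, T. Kriecherbauer, K. T.-R. McLaughlin, S. Venakides and X. Zhou, \emph{Strong asymptotics of orthogonal polynomials with respect to exponential weights}, Comm. Pure Appl. Math. 52 (1999).
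\bibitem{DK} M. Duits and A. B. J. Kuijlaars, \emph{The two-periodic Aztec diamond and matrix valued orthogonal polynomials}, J. Eur. Math. Soc. 23 (2021).
\bibitem{Fay} J. D. Fay, \emph{Theta functions on Riemann surfaces}, Lecture Notes in Math. 352, Springer, 1973.
\bibitem{Fock} V. V. Fock, \emph{Inverse spectral problem for GK integrable system}, arXiv:1503.00289.
\bibitem{GMN} D. Gaiotto, G. W. Moore and A. Neitzke, \emph{Spectral networks}, Ann. Henri Poincar\'e 14 (2013).
\bibitem{GS} M. Gromov and R. Schoen, \emph{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES 76 (1992).
\bibitem{HK} M. J. van Horssen and A. B. J. Kuijlaars, \emph{Asymptotic analysis of a $3\times3$-doubly periodic random lozenge tiling model of a hexagon}, arXiv:2611.24278.
\bibitem{Joh} K. Johansson, \emph{Discrete polynuclear growth and determinantal processes}, Comm. Math. Phys. 242 (2003).
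\bibitem{Ken} R. Kenyon, \emph{Local statistics of lattice dimers}, Ann. Inst. H. Poincar\'e Probab. Statist. 33 (1997).
\bibitem{KO} R. Kenyon and A. Okounkov, \emph{Planar dimers and Harnack curves}, Duke Math. J. 131 (2006).
\bibitem{Kui} A. B. J. Kuijlaars, \emph{Matrix valued orthogonal polynomials arising from hexagon tilings with $3\times3$-periodic weightings}, arXiv:2412.03115.
\bibitem{TW} C. A. Tracy and H. Widom, \emph{The Pearcey process}, Comm. Math. Phys. 263 (2006).
\bibitem{W} M. Wolf, \emph{On the existence of Jenkins--Strebel differentials using harmonic maps from surfaces to graphs}, Ann. Acad. Sci. Fenn. Ser. A I Math. 20 (1995).
\end{thebibliography}

\end{document}
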